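\documentclass[12pt,leqno]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ntt}[thm]{}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\af}{\mathbb{A}}
\newcommand{\pl}{\mathbb{P}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Mot}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\MS}{MS}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Res}{Res}
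\DeclareMathOperator{\pr}{pr}

\title{Geometrically split norm varieties\\ for symbols of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that, for every prime $p$, every non-zero symbol modulo $p$ over a field of characteristic $0$ has a geometrically cellular norm variety. It also has a norm variety whose integral Chow motive is split by every splitting field of the cyclic algebra formed by the first two slots. As applications we show that generalized Rost motives exist with integral coefficients, and we represent torsion classes in their Chow groups by smaller norm varieties.
\end{abstract}

\section{Introduction}

This paper is about geometric models of norm varieties. Let $p$ be a prime, $A$ a cyclic algebra of degree $p$ over a field $k$ of characteristic $0$, and
$$\alpha=[A]\cup(c_3)\cup\dots\cup(c_n)\in H^n(k,\mu_p^{\otimes(n-1)})$$
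a non-zero symbol. We construct a norm variety $X$ of $\alpha$ whose integral motive is a sum of Tate motives over every splitting field of $A$. We show that, with integral coefficients,
$$\Mot(X)\simeq R\oplus N,$$
where $R$ becomes $\zz\oplus\zz(b)\oplus\dots\oplus\zz((p-1)b)$, $b=\frac{p^{n-1}-1}{p-1}$, over every splitting field of $\alpha$ (Theorem~\ref{mainthm}). We also construct a norm variety of $\alpha$ which is a twisted form of a cellular variety (Theorem~\ref{cellthm}). There is no restriction on $p$ or $n$.

The classical examples of such varieties are Severi--Brauer varieties, for $n=2$, and the norm quadrics studied by Rost \cite{Ro98a}, for $p=2$. Semenov \cite{Se08} treated $p=n=3$ by compactifying the Merkurjev--Suslin variety $\Nrd=c$ to a form of a hyperplane section of $\mathrm{Gr}(3,6)$. Karpenko and Merkurjev \cite{KM18} treated $n=3$ and all $p$. In these cases the complement of the Rost motive is known as well. For $(p,n)=(3,4)$ one has homogeneous varieties coming from Albert algebras. In general, norm varieties and their Rost motives with $\zz_{(p)}$-coefficients exist by the work of Rost and Voevodsky (see \cite{SJ06}, \cite{HW09}, \cite{Vo11}). However, the construction passes through $n-2$ unspecified resolutions of singularities and leaves the motive of the variety undetermined even over an algebraic closure. The lack of good geometric models for odd $p$ is one of the two difficulties singled out in the introduction of \cite{Vo11}. To our knowledge, neither geometrically split norm varieties nor integral Rost motives were known to exist for general $p$ and $n$. We do not decompose the complement $N$ for $n\ge4$.

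Section~\ref{notation} lists the known results that we use. In Section~\ref{decomposition} we define higher Merkurjev--Suslin varieties, realize a smooth model as a linear section of a compactification of a reductive group, and split off the motive $R$. Section~\ref{cellular} contains the cellular construction. In Section~\ref{sectorsion} we produce a torsion cycle on $X$ in each of the dimensions $p-1,\dots,p^{n-2}-1$.

The proofs rest on the polynomials from Rost's chain lemma, the local structure of wonderful compactifications, the method of Bia{\l}ynicki-Birula \cite{BB73}, and the functoriality of resolution of singularities.

\section{Notation}\label{notation}

\begin{ntt}\label{symbols}
Throughout, $k$ is a field of characteristic $0$, $A$ is a cyclic $k$-algebra of prime degree $p$, $n\ge3$, and $c_3,\dots,c_n\in k^*$. For $2\le j\le n$ put
$$\alpha_j=[A]\cup(c_3)\cup\dots\cup(c_j),\qquad d_j=p^{j-1}-1.$$
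We write $\alpha=\alpha_n$ and $b=d_n/(p-1)$, and we assume $\alpha\ne0$. Every symbol in $H^n(k,\mu_p^{\otimes(n-1)})$ has this form. Recall that $[A]\cup(\Nrd x)=0$ for $x\in A^*$.

A projective variety is called \emph{anisotropic} if the degrees of all its closed points are divisible by $p$, and \emph{isotropic} otherwise. A \emph{norm variety} of $\alpha$ is a smooth projective geometrically irreducible variety $X$ of dimension $d_n$ such that, for every field extension $L/k$, one has $\alpha_L=0$ if and only if $X_L$ is isotropic. Norm varieties exist (see \cite{SJ06} Theorem~1.21 and \cite{KM13} \S~4).

If $X$ is smooth and $\alpha_{k(X)}=0$, then by specialization $\alpha$ vanishes at every point of $X$. So in this case the ``if'' part of the definition is automatic.
\end{ntt}

\begin{ntt}\label{motives}
We denote by $\Mot(X)$ the integral Chow motive of a smooth projective variety $X$. A motive is \emph{split} if it is a finite sum of Tate motives $\zz(i)$. A direct summand of a split motive is split. The \emph{multiplicity} of a correspondence $\gamma\in\CH_{\dim X}(X\times Y)$ is the number $m$ with $\pr_{1*}\gamma=m[X]$.

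A variety is \emph{cellular} if it has a finite filtration by closed subsets whose successive differences are affine spaces. A smooth projective cellular variety has a split motive. If $\Gm$ acts on a smooth projective variety $X$, then the components of the fixed locus are smooth and $\Mot(X)$ is a sum of Tate twists of their motives (see \cite{Br05} Theorem~3.3).
\end{ntt}

\begin{ntt}[Resolution]\label{resolution}
We write $\Res(V)\to V$ for the functorial resolution of singularities (see \cite{Ko07} Theorem~3.36). It is projective, it is an isomorphism over the smooth locus, and it commutes with smooth morphisms and field extensions. In particular, an action of an algebraic group on $V$ lifts to $\Res(V)$.
\end{ntt}

\begin{ntt}[Degree formula]\label{degree}
Let $d=p^m-1$ with $m\ge1$. Denote by $s_d$ the characteristic class given by the sum of the $d$-th powers of the Chern roots. For a smooth projective variety $Y$ of dimension $d$ the number $s(Y)=\deg s_d(T_Y)$ is divisible by $p$.

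For an anisotropic projective variety $V$ there is a homomorphism
$$\theta\colon\CH_d(V)\to\zz/p\quad\text{with}\quad\theta(f_*[Y])=s(Y)/p$$
for every morphism $f\colon Y\to V$ from such a $Y$. It commutes with push-forwards between anisotropic varieties. This form of Rost's degree formula follows from the isomorphism $\Omega_*(V)\otimes_{\mathbb L}\zz=\CH_*(V)$ for algebraic cobordism (see \cite{LM07} Theorem~4.5.1). Indeed, $s$ is defined on $\Omega_d(V)$. Its value on $[M]\cdot[Y'\to V]$ with $\dim M>0$ is $0$ if $\dim Y'>0$, and is $s(M)\deg Y'\in p^2\zz$ if $\dim Y'=0$.
\end{ntt}

\begin{ntt}\label{criterion}
We use the following well-known consequence. Let $X$ be smooth, projective and geometrically irreducible of dimension $d_n$. If $\alpha_{k(X)}=0$ and $s(X)\not\equiv0\pmod{p^2}$, then $X$ is a norm variety.

To see this, take any norm variety $X'$. It is isotropic over $k(X)$. Hence there are a smooth projective variety $Y$ of dimension $d_n$ and morphisms $f\colon Y\to X$ and $g\colon Y\to X'$ with $\deg f$ prime to $p$. By \ref{degree},
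$$\deg g\cdot s(X')\equiv s(Y)\equiv\deg f\cdot s(X)\pmod{p^2},$$
so $\deg g$ is prime to $p$. The map $f_*g^*$ on zero-cycles shows that $X_L$ is isotropic whenever $X'_L$ is.
\end{ntt}

\begin{ntt}[Rost motives]\label{rost}
Put $\cT=\bigoplus_{i=0}^{p-1}\zz(ib)$. The motive of any norm variety of $\alpha$ with $\zz_{(p)}$-coefficients has an indecomposable summand $\cR$, the \emph{Rost motive}. It depends only on $\alpha$, and $\cR_L\simeq\cT\otimes\zz_{(p)}$ whenever $\alpha_L=0$. Every endomorphism of $\cR$ of multiplicity $1$ is invertible (see \cite{KM13} Theorem~4.1, Proposition~3.4 and Lemma~3.3). Moreover, $\CH_{d_j}(\cR)\simeq\zz/p$ for $2\le j\le n-1$ (see the appendix on Chow groups of Rost motives in \cite{KM13}).
\end{ntt}

\begin{ntt}[Norm principle]\label{normprinciple}
A field is \emph{$p$-special} if the degrees of its finite extensions are powers of $p$. Let $L/k$ be $p$-special, let $\beta\ne0$ be a symbol of degree at least $2$ over $L$, and let $c\in L^*$ satisfy $\beta\cup(c)=0$. Then $c$ is a norm from an extension $E/L$ of degree $p$ with $\beta_E=0$. Indeed, $c$ is a product of norms from closed points of a norm variety of $\beta$ by \cite{MS10} Theorem~2.1, and a single point of degree $p$ suffices by \cite{SJ06} Theorem~1.21. The extension $E/L$ is cyclic, since $L$ is $p$-special.
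\end{ntt}

\section{Motivic decomposition}\label{decomposition}

\begin{dfn}
Define polynomial functions $\Phi_j$ on $A^{p^{j-2}}$ by $\Phi_2=\Nrd$ and
$$\Phi_j(x_0,\dots,x_{p-1})=\Phi_{j-1}(x_0)\prod_{i=1}^{p-1}\bigl(1-c_j^{-1}\Phi_{j-1}(x_i)\bigr),\qquad x_i\in A^{p^{j-3}}.$$
The \emph{higher Merkurjev--Suslin variety} $\MS=\MS(A,c_3,\dots,c_n)$ is the affine hypersurface $\Phi_{n-1}=c_n$. Its dimension is $d_n$.
\end{dfn}

This recursion, and its use to produce norm varieties, are due to Rost, who starts it with the function $t^p$ (see \cite{Ro98b} and \cite{HW09} \S~3). We start with $\Nrd$ because its kernel is connected. This will be essential in Lemma~\ref{split}.

\begin{ntt}\label{group}
We first rewrite the equation of $\MS$ as a system of linear equations in characters of a reductive group.

Index the arguments of $\Phi_j$ by the vertices of a rooted tree $\Gamma_j$. The tree $\Gamma_2$ has one vertex. The tree $\Gamma_j$ is made of $p$ copies of $\Gamma_{j-1}$, numbered $0,\dots,p-1$. Its root is the root of copy $0$. The roots of the other copies become additional children of this root and receive the label $c_j$.

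Put $\Gamma=\Gamma_{n-1}$. Let $o$ be its root, $\Gamma'=\Gamma\setminus\{o\}$, and $c(v)$ the label of $v\in\Gamma'$. Consider the group
$$H=\GL_1(A)^{\Gamma}\times\Gm^{\Gamma'}$$
with coordinates $x_v$ $(v\in\Gamma)$ and $z_v$ $(v\in\Gamma')$, and its characters
$$y_v=\Nrd(x_v)\prod_{w\text{ a child of }v}z_w\qquad(v\in\Gamma).$$
The characters $y_v$ and $z_v$ define an exact sequence
\begin{equation}\label{exact}
1\to G\to H\xrightarrow{\ \pi\ }S\to1,\qquad G=\SL_1(A)^\Gamma,\quad S=\Gm^\Gamma\times\Gm^{\Gamma'}.
\end{equation}
Embed $S$ in the toric variety $\Pi=\pl^1\times(\pl^2)^{\Gamma'}$ with coordinates $(1:y_o)$ and $(1:y_v:z_v)$. Let $B\subset\Pi$ be the product of the point $y_o=c_n$ and the lines
$$z_v=1-c(v)^{-1}y_v\qquad(v\in\Gamma').$$

Put $X^0=\pi^{-1}(B\cap S)$. Eliminating the $z_v$, starting from the leaves, gives $y_o=\Phi_{n-1}(x)$. Thus $X^0$ is an open subset of $\MS$. It is a $G$-torsor over $B\cap S$, so it is geometrically irreducible and has a point over every splitting field of $A$.
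\end{ntt}

\begin{dfn}\label{defX}
Let $W$ be the wonderful compactification of the adjoint group $\PGL_1(A)^\Gamma$. The homomorphism $H\to\PGL_1(A)^\Gamma\times S$ is an isogeny. Let $Z$ be the resolution~\ref{resolution} of the normalization of $W\times\Pi$ in the field $k(H)$. It is a smooth projective $H\times H$-equivariant compactification of $H$, with equivariant morphisms $Z\to W$ and $\bar\pi\colon Z\to\Pi$. We put
$$X=X(A,c_3,\dots,c_n)=\bar\pi^{-1}(B),$$
the scheme-theoretic preimage. The group $G\times G$ acts on $X$.
\end{dfn}

\begin{lem}\label{smooth}
The variety $X$ is smooth, and $X^0$ is dense in $X$.
\end{lem}
\begin{proof}
Each line in the definition of $B$ avoids the three coordinate points of $\pl^2$ and is transversal to the coordinate lines. So $B$ is transversal to all $S$-orbits in $\Pi$, that is, the action map $S\times B\to\Pi$ is smooth. By (\ref{exact}) the map $H\times B\to\Pi$, $(h,\beta)\mapsto\pi(h)\beta$, is smooth too. Its base change along $\bar\pi$ is
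$$H\times X\to Z,\qquad(h,x)\mapsto hx.$$
Hence $H\times X$ is smooth, and so is $X$. The preimage of the dense open subset $H\subset Z$ under this smooth map is dense, and it equals $H\times X^0$.
\end{proof}

\begin{lem}\label{split}
If a field extension $L/k$ splits $A$, then $\Mot(X_L)$ is split.
\end{lem}
\begin{proof}
We work over $L$. Let $T\subset H$ be the diagonal torus. Then $T'=T\cap G$ is a split torus and $T/T'=S$.

We recall the local structure of $W$ (see \cite{BK05} \S~6.1; it is used in \cite{KM18} \S~6 for the case $n=3$). Let $U^-$ and $U$ be the unipotent radicals of two opposite Borel subgroups containing $T$. The diagonal torus of the adjoint group has an affine toric embedding $\af^r\subset W$, which meets the adjoint group exactly in that torus, such that the action map $U^-\times\af^r\times U\to W$ is an open immersion. The $T\times T$-fixed points of $W$ are the translates of $0\in\af^r$ by pairs of elements of the Weyl group.

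Let $\Sigma\subset Z$ be the preimage of $\af^r$. By equivariance $U^-\times\Sigma\times U$ is open in $Z$. Hence $\Sigma$ is smooth and contains $\Sigma\cap H=T$ as a dense open subset. So $\Sigma$ is a toric variety for $T$. The group $T\times T$ acts on it through $(t_1,t_2)\mapsto t_1t_2^{-1}$, and $\bar\pi\colon\Sigma\to\Pi$ is a toric morphism.

Choose a one-parameter subgroup $\lambda$ of $T'\times T'$ which has the same fixed points on $W$ as $T\times T$. It acts on $X$. By \ref{motives} it suffices to show that the motive of the fixed locus $X^\lambda$ is split.

The locus $Z^\lambda$ lies over the finite set $W^\lambda$. The Weyl group has representatives in $G(L)$. Therefore the part of $Z^\lambda$ over a given point is carried by an element of $(G\times G)(L)$, which preserves $X$, to the fixed locus of another one-parameter subgroup of $T'\times T'$ in the fibre over $0$. The latter locus is a closed union of $T$-orbits in $\Sigma$. So $X^\lambda$ has a filtration by closed subsets whose successive differences are isomorphic to varieties $O\cap X$, where $O$ is a $T$-orbit in $\Sigma$.

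Such an orbit is a quotient torus of $T$. It is mapped by $\bar\pi$ onto an $S$-orbit $O'=S/S_1$, where $S_1$ is a subtorus. The kernel of $T\to O'$ is an extension of $S_1$ by $T'$, hence connected. So the kernel of $O\to O'$ is connected, and $O\simeq O'\times\Gm^l$ over $O'$. Thus
$$O\cap X\simeq(O'\cap B)\times\Gm^l.$$
The variety $O'\cap B$ is empty, or is a product of rational points and of copies of $\pl^1$ with three rational points removed. Hence $O\cap X$ is an open subset of an affine space.

We finish by a standard argument. For every variety $V$ the external product $\CH(O\cap X)\otimes\CH(V)\to\CH((O\cap X)\times V)$ is surjective. By the localization sequence the same holds with $X^\lambda$ in place of $O\cap X$. So the diagonal of $X^\lambda$ is a sum of external products. This means that the identity of $\Mot(X^\lambda)$ factors through a split motive. Therefore $\Mot(X^\lambda)$ is split.
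\end{proof}

\begin{lem}\label{isnorm}
The variety $X$ is a norm variety of $\alpha$, and $s(X)\not\equiv0\pmod{p^2}$.
\end{lem}
\begin{proof}
We use a singular model of $X$ inside a tower of projective bundles of the kind considered by Rost (cf.\ \cite{HW09} \S~4).

1. For $2\le j\le n-1$ we define a smooth projective variety $Q_j$ of dimension $p^j-1$, a globally generated line bundle $\cL_j$ on it, and a section $\varphi_j$ of $\cL_j^p$. Start with $Q_2=\pl(A)$, $\cL_2=\cO(1)$ and $\varphi_2=\Nrd$.

Given $Q_j$, let $P_j\to Q_j$ be the bundle of lines in $\cO\oplus\cL_j^{-1}$, and let $\cN_j=\cO_{P_j}(1)$. This line bundle is globally generated. The two projections give sections $w$ of $\cN_j$ and $u$ of $\cN_j\otimes\cL_j^{-1}$ without common zeros. Put
$$\psi_j=w^p-c_{j+1}^{-1}u^p\varphi_j\in H^0(P_j,\cN_j^p),$$
$$Q_{j+1}=Q_j\times P_j^{p-1},\qquad\cL_{j+1}=\cL_j\boxtimes\cN_j^{\boxtimes(p-1)},\qquad\varphi_{j+1}=\varphi_j\boxtimes\psi_j^{\boxtimes(p-1)}.$$

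The open subset $w\ne0$ of $P_j$ is the total space of $\cL_j^{-1}$, on which $\varphi_j$ is a function. By induction it contains $(A\setminus0)^{\Gamma_j}$ as an open subset, and there this function is $\Phi_j$. Let $D$ be the divisor $\psi_{n-1}=0$ in $P=P_{n-1}$. It is finite and flat over $Q_{n-1}$, and $X^0$ is the preimage in $D$ of a dense open subset of $Q_{n-1}$. So $D$ is integral and birational to $X$.

2. We claim that at every point of $Q_j$ the following holds over the residue field:
\begin{equation}\label{values}
\alpha_j=0\ \text{ if }\varphi_j=0,\qquad\alpha_j\cup(\varphi_j)=0\ \text{ if }\varphi_j\ne0.
\end{equation}
Here the value of $\varphi_j$ is defined up to $p$-th powers. For $j=2$ these are standard properties of the reduced norm. Assume (\ref{values}) for $j$. It suffices to prove the same statement for $\alpha_{j+1}$ and $\psi_j$ at a point of $P_j$. Write $c=c_{j+1}$.

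If $\varphi_j=0$, then $\alpha_j=0$ and there is nothing to prove. If $u=0$, then $\psi_j$ is a non-zero $p$-th power. If $w=0$ and $\varphi_j\ne0$, then $(\psi_j)=(\varphi_j)-(-c)$, and we use $(c)\cup(-c)=0$. In the remaining case put $t=c^{-1}(u/w)^p\varphi_j$. Then $\alpha_{j+1}=-\alpha_j\cup(t)$ and $\psi_j=w^p(1-t)$. So $\alpha_{j+1}=0$ if $t=1$, and otherwise the Steinberg relation applies.

In particular, $\alpha$ vanishes at every point of $D$. Hence $\alpha_{k(X)}=0$, and both $D$ and $X$ are anisotropic.

3. Put $e_j=\deg c_1(\cL_j)^{p^j-1}$. The divisor $w=0$ in $P_j$ is a copy of $Q_j$ on which $\cN_j$ restricts to $\cL_j$. So $\deg c_1(\cN_j)^{p^j}=e_j$, and
$$e_2=1,\qquad e_{j+1}=\frac{(p^{j+1}-1)!}{(p^j-1)!\,((p^j)!)^{p-1}}\;e_j^p.$$
There are no carries in the base $p$ addition of $p^j-1$ and $p-1$ copies of $p^j$. Therefore the multinomial coefficient is prime to $p$, and so are all the $e_j$.

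4. Write $d=d_n$, $\cN=\cN_{n-1}$ and $h=c_1(\cN)$. By Bertini's theorem there are smooth divisors $D_m\in|\cN^m|$ for $m=1$ and $m=p$. By adjunction
$$s(D_m)=m\deg\bigl(h\,s_d(T_P)\bigr)-m^{d+1}e_{n-1}.$$
Since $p$ divides $s(D_1)$, we get $\deg(h\,s_d(T_P))\equiv e_{n-1}\pmod p$. Hence
$$s(D_p)\equiv p\,e_{n-1}\pmod{p^2}.$$

The class $[D_p\to P]=c_1(\cN^p)\in\Omega_d(P)$ vanishes on $P\setminus D$, where $\cN^p$ is trivial. By localization it is the push-forward of some $\delta\in\Omega_d(D)$. The image of $\delta$ in $\CH_d(D)=\zz\cdot[D]$ pushes forward to the non-torsion class $ph$, so it equals $[D]$. Thus $\theta([D])=s(D_p)/p\ne0$ in $\zz/p$.

Finally, take a smooth projective variety with birational morphisms to $D$ and to $X$. Applying \ref{degree} to both morphisms gives $s(X)/p=\theta([D])$ in $\zz/p$. The lemma now follows from \ref{criterion}.
\end{proof}

Since the motive of $X$ is split by an extension of degree $p$, we can pass from $\zz_{(p)}$-coefficients to integral ones.

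\begin{thm}\label{mainthm}
Let $\alpha=[A]\cup(c_3)\cup\dots\cup(c_n)$ be a non-zero symbol modulo $p$ over a field $k$ of characteristic $0$. Then $X=X(A,c_3,\dots,c_n)$ is a norm variety of $\alpha$ whose integral motive is split over every splitting field of $A$. Moreover,
$$\Mot(X)\simeq R\oplus N$$
with integral coefficients, where $R$ is indecomposable, $R\otimes\zz_{(p)}$ is the Rost motive of $\alpha$, and
$$R_L\simeq\zz\oplus\zz(b)\oplus\dots\oplus\zz((p-1)b)$$
for every field extension $L/k$ with $\alpha_L=0$.
\end{thm}
\begin{proof}
The first assertion is contained in Lemmas~\ref{split} and~\ref{isnorm}.

Let $K/k$ be a cyclic extension of degree $p$ splitting $A$, and let $F=k(\SB(A))$. By Lemma~\ref{split} the maps $\CH(X_F)\to\CH(X_{KF})\leftarrow\CH(X_K)$ are isomorphisms. So the Galois group of $K/k$ acts trivially on the lattice $\CH(X_K)$, and likewise on $\CH(X_K\times X_K)$. In particular, $(\cores_{K/k}\gamma)_K=p\gamma$ for all cycles $\gamma$ in these groups. We shall glue morphisms by means of the exact sequence
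\begin{equation}\label{glue}
0\to M\to M_{(p)}\oplus M[1/p]\to M\otimes\qq,
\end{equation}
valid for every abelian group $M$.

By \ref{rost} there are morphisms $\iota\colon\cR\to\Mot(X)\otimes\zz_{(p)}$ and $\rho\colon\Mot(X)\otimes\zz_{(p)}\to\cR$ with $\rho\iota=1$. Identify $\cR_K$ with $\cT\otimes\zz_{(p)}$. The components of $\iota_K$ are elements of $\CH_{ib}(X_K)\otimes\zz_{(p)}$ not divisible by $p$. After changing the identification by units of $\zz_{(p)}$, they are primitive vectors of the lattices $\CH_{ib}(X_K)$. Then $\iota_K$ comes from an integral morphism $\xi\colon\cT\to\Mot(X_K)$ which has an integral left inverse $\eta$.

Choose an integer $m\equiv1\pmod p$ such that $m\rho_K$ is integral, and put
$$\rho'=m\rho-\frac{m-1}{p}\cores_{K/k}(\eta).$$
Then $\rho'_K=m\rho_K-(m-1)\eta$ is integral and $\rho'_K\xi=1$. So $\rho'\iota$ has multiplicity $1$ and is invertible by \ref{rost}. Therefore
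$$e'=\iota(\rho'\iota)^{-1}\rho'$$
is a projector with $\zz_{(p)}$-coefficients and image $\cR$, and $e'_K=\xi\rho'_K$ is integral.

Put $e''=\frac1p\cores_{K/k}(\xi\rho'_K)$. Restriction to $K$ is injective once $p$ is inverted, and $e''_K=e'_K$. So $e''$ is a projector with $\zz[1/p]$-coefficients which agrees with $e'$ over $\qq$. By (\ref{glue}) both come from one integral projector $e$. Let $R=(X,e)$ and $N=(X,1-e)$. Then $R\otimes\zz_{(p)}\simeq\cR$, and $\xi$ is an isomorphism $\cT\to R_K$.

A summand of $R$ which vanishes with $\zz_{(p)}$-coefficients vanishes over $K$, hence with $\zz[1/p]$-coefficients, hence integrally. So $R$ is indecomposable, because $\cR$ is.

Let $\alpha_L=0$, and let $L'$ be a composite of $L$ and $K$. Its degree over $L$ is $1$ or $p$. By \ref{rost} there is an isomorphism $\cT\to R_L$ with $\zz_{(p)}$-coefficients, and after rescaling its components it restricts to $\xi_{L'}$. With $\zz[1/p]$-coefficients the morphism $[L':L]^{-1}\cores_{L'/L}(\xi_{L'})$ also restricts to $\xi_{L'}$. It is an isomorphism, with inverse obtained in the same way from $\rho'_K$. By (\ref{glue}) these two isomorphisms glue, and so do their inverses. Thus $R_L\simeq\cT$.
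\end{proof}

\begin{rem}
For $n=3$, Lemma~\ref{split} is the hypothesis of \cite{KM18} Theorem~1.1, and that theorem shows that $N\otimes\zz_{(p)}$ is a sum of Tate twists of the motive of $\SB(A)$. For $n\ge4$ we assert only that $N$ is split by every splitting field of $A$.
\end{rem}

\section{Cellularity}\label{cellular}

Lemma~\ref{split} does not provide a cell decomposition of $X$. In this section we obtain one for a different norm variety. We modify the standard construction of \cite{SJ06} \S~2 by taking cyclic powers instead of symmetric powers. Cyclic powers also underlie Rost's degree formula (see \cite{SJ06} \S~3). Their advantage for us is that their singularities are toric.

\begin{dfn}
Let $C=\zz/p$. For $c\in k^*$ let $\pl_c$ be the projective space of lines in $k[t]/(t^p-c)$, on which the generator of $C$ acts as multiplication by $t$. Define
$$Y_2=\SB(A),\qquad Y_j=\Res\bigl((Y_{j-1}^p\times\pl_{c_j})/C\bigr)\quad(3\le j\le n),$$
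where $C$ permutes the factors of $Y_{j-1}^p$ cyclically.
\end{dfn}

\begin{thm}\label{cellthm}
The variety $Y_n$ is a norm variety of $\alpha$, and it is cellular over an algebraic closure of $k$.
\end{thm}

\begin{ntt}
Until the end of the proof of Lemma~\ref{step} we work over an algebraically closed field. For the induction we need cells which come with \'etale tubular neighbourhoods.

Let $Y$ be a smooth variety. A locally closed subvariety $E\subset Y$ is a \emph{framed cell} if there are a quasi-projective variety $U$, a vector space $V$ with a linear subspace $V_0$, and \'etale morphisms
$$Y\xleftarrow{\ f\ }U\xrightarrow{\ g\ }V$$
such that $f^{-1}(E)=g^{-1}(V_0)$, and this subvariety maps isomorphically onto both $E$ and $V_0$. A \emph{framed paving} of a locally closed subset of $Y$ is a partition into framed cells $E_1,\dots,E_r$ such that every $E_1\cup\dots\cup E_i$ is closed in that subset. The standard cells of a projective space form a framed paving, and a product of framed cells is a framed cell.
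\end{ntt}

\begin{lem}\label{toric}
Let $V$ be a faithful representation of $C$ and $V_0$ a subrepresentation. Then $\Res(V/C)$ is a smooth toric variety. The preimage of $V_0/C$ in it has a framed paving in which each cell is a coordinate subspace of a toric chart isomorphic to $\af^{\dim V}$.
\end{lem}
\begin{proof}
Choose a basis of eigenvectors of $V$ containing a basis of $V_0$, and let $T$ be the diagonal torus. By \ref{resolution} the torus $T/C$ acts on $\widetilde V=\Res(V/C)$, so $\widetilde V$ is toric.

Choose a one-parameter subgroup $\lambda$ of $T$ with positive weights on $V_0$ and negative weights on the other basis vectors. These conditions define a non-empty open cone. So we may also assume that $\lambda$ is not in the linear span of any cone of dimension less than $\dim V$ in the fan of $\widetilde V$.

For $v\in V$ the limit of $\lambda(t)v$ as $t\to0$ exists if and only if $v\in V_0$. The morphisms $V\to V/C$ and $\widetilde V\to V/C$ are proper. Hence the preimage of $V_0/C$ is exactly the set of points of $\widetilde V$ for which the limit exists. By the choice of $\lambda$, such a limit is the origin of the chart $U_\sigma\simeq\af^{\dim V}$ of a maximal cone $\sigma$. The points with this limit lie in $U_\sigma$, and they form the coordinate subspace on which $\lambda$ has positive weights.

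It remains to order these cells. Embed $\widetilde V$ equivariantly in the projective space of a representation of $\Gm$. For a point $x$ let $\nu(x)$ be the least weight in which $x$ has a non-zero component. The function $\nu$ is constant on each cell, and the sets $\nu\ge m$ are closed. On the set $\nu=m$ the limit map is a morphism, so each cell with $\nu=m$ is open and closed in the union of these cells. We list the cells in decreasing order of $\nu$.
\end{proof}

\begin{lem}\label{step}
If a smooth projective variety $Y$ has a framed paving, then so does $\widetilde Y=\Res((Y^p\times\pl_c)/C)$.
\end{lem}
\begin{proof}
Let $E_1,\dots,E_r$ be the paving of $Y$. As a $C$-variety, $\pl_c$ is the projective space of the regular representation. A basis of eigenvectors gives a paving of it by $C$-stable cells $F_1,\dots,F_p$. Each $F_l$ is a subrepresentation of a standard affine chart $A_l$, on which $C$ acts linearly and faithfully.

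The products
$$E=E_{i_1}\times\dots\times E_{i_p}\times F_l$$
partition $Y'=Y^p\times\pl_c$. Call $i_1+\dots+i_p+l$ the level of $E$. The set $\overline E\setminus E$ is contained in cells of smaller level, and $C$ permutes the cells of each level. So it is enough to find, for each $E$, a framed paving of the preimage in $\widetilde Y$ of the image of $E$ in $Y'/C$.

Suppose first that the indices $i_1,\dots,i_p$ are not all equal. Then the $p$ translates of $E$ are distinct, and none of them meets the closure of another. So $E$ maps isomorphically onto its image, which lies in the smooth locus of $Y'/C$. Take the product framing $U\to Y'$ of $E$. Remove from $U$ the preimages of the fixed locus and of the closures of the other translates. Composing with the quotient map, which is \'etale outside the fixed locus, gives a framing of the image of $E$ in $\widetilde Y$.

Now let $E=E_i^p\times F_l$, and let $Y\leftarrow U\to V\supset V_0$ be a framing of $E_i$. Put
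$$U'=U^p\times A_l,\qquad V'=V^p\times A_l,\qquad V'_0=V_0^p\times F_l.$$
We obtain a $C$-equivariant framing $Y'\xleftarrow{f}U'\xrightarrow{g}V'$ of $E$. Write $E'=f^{-1}(E)=g^{-1}(V'_0)$.

The variety $f^{-1}(Y'^C)$ is \'etale over $Y'^C$, and $C$ acts on it over $Y'^C$. Hence the fixed points form an open subset of it. So the non-fixed points of $U'$ which $f$ maps to fixed points form a closed $C$-stable subset. This subset misses $E'$, because $f$ is injective on $E'$. The same is true for $g$. Remove both subsets from $U'$.

Then $f$ and $g$ preserve stabilizers, so they induce \'etale morphisms
$$Y'/C\leftarrow U'/C\to V'/C.$$
The preimages of $E/C$ and of $V'_0/C$ both equal $E'/C$, which maps isomorphically onto each of them. By \ref{resolution}, base change gives \'etale morphisms
$$\widetilde Y\leftarrow\Res(U'/C)\to\Res(V'/C).$$
The preimages of $E/C$, $E'/C$ and $V'_0/C$ in these three varieties are related in the same way. In particular, they are isomorphic. Use this isomorphism to transport the paving of Lemma~\ref{toric} to $\widetilde Y$. A cell which comes from a coordinate subspace of $U_\sigma$ is framed by the preimage of $U_\sigma$ in $\Res(U'/C)$.
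\end{proof}

\begin{proof}[Proof of Theorem~\ref{cellthm}]
Over an algebraic closure $Y_2$ is a projective space, so all the $Y_j$ are cellular by Lemma~\ref{step}. They are smooth, projective and geometrically irreducible, and $\dim Y_j=pd_{j-1}+p-1=d_j$. We show by induction that $Y_j$ is a norm variety of $\alpha_j$. This is classical for $j=2$.

Let $L/k$ be a field extension and $E/L$ a $C$-Galois algebra. The twist of $Y_{j-1}^p\times\pl_{c_j}$ by $E$ is
\begin{equation}\label{twist}
\mathrm R_{E/L}\bigl((Y_{j-1})_E\bigr)\times\pl_{c_j}^E.
\end{equation}
The first factor is a Weil restriction. The second is the Severi--Brauer variety of the cyclic algebra $(E/L,c_j)$ or of its opposite. So (\ref{twist}) has an $L$-point if and only if $Y_{j-1}(E)\ne\emptyset$ and $c_j$ is a norm from $E$.

The fibre of the quotient map over the generic point of $Y_j$ is a $C$-Galois algebra $E$ over $L=k(Y_j)$, and for this $E$ the variety (\ref{twist}) has an $L$-point. Writing $c_j=N_{E/L}(u)$, we get
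$$(\alpha_j)_L=\cores_{E/L}\bigl((\alpha_{j-1})_E\cup(u)\bigr)=0.$$

Conversely, let $(\alpha_j)_L=0$. To show that $(Y_j)_L$ is isotropic we may assume that $L$ is $p$-special. There is a $C$-Galois algebra $E/L$ which splits $\alpha_{j-1}$ and from which $c_j$ is a norm. Indeed, take the split algebra if $(\alpha_{j-1})_L=0$, and use \ref{normprinciple} otherwise. The factors of $E$ are $p$-special, so $Y_{j-1}(E)\ne\emptyset$ by induction. Thus the smooth variety (\ref{twist}) has an $L$-point. Twisting does not change the quotient by $C$, so (\ref{twist}) admits a rational map to $(Y_j)_L$. By the Lang--Nishimura lemma $Y_j(L)\ne\emptyset$.
\end{proof}

\section{Torsion}\label{sectorsion}

We return to the variety $X$ and the motive $R=(X,e)$ of Theorem~\ref{mainthm}. For $p=n=3$, Semenov found $3$-torsion in the group $\CH_2$ of his variety (see \cite{Se08}). The Chow groups of all Rost motives were later computed in \cite{KM13}. Here we identify generators in the dimensions $d_j$.

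\begin{ntt}
Put $X_2=\SB(A)$ and $X_j=X(A,c_3,\dots,c_j)$ for $3\le j\le n-1$. The symbol $\alpha$ vanishes over $k(X_j)$, so $X$ is isotropic over this field. Since $X$ has a point of degree $p$, it has a zero-cycle of degree $1$ over $k(X_j)$. The closure of such a cycle is a correspondence $\gamma_j$ of multiplicity $1$ from $X_j$ to $X$. Define
$$z_j=(e\circ\gamma_j)_*[X_j]\in\CH_{d_j}(R)\subset\CH_{d_j}(X).$$
\end{ntt}

\begin{thm}\label{torsion}
For $2\le j\le n-1$ the cycle $z_j\in\CH_{p^{j-1}-1}(X)$ has order $p$. It generates the direct summand $\CH_{p^{j-1}-1}(R)$.
\end{thm}
\begin{proof}
Let $K/k$ be an extension of degree $p$ splitting $A$. Since $0<d_j<b$, we have $\CH_{d_j}(R_K)=0$. So $\CH_{d_j}(R)$ is killed by $p$. It therefore coincides with $\CH_{d_j}(\cR)$, which has order $p$ by \ref{rost}. It remains to show that $z_j\ne0$.

The correspondence $\gamma=e\circ\gamma_j\in\CH_{d_j}(X_j\times X)$ has multiplicity $1$. Thus $\pr_{1*}\gamma=[X_j]$ and $\pr_{2*}\gamma=z_j$. The varieties $X_j$, $X$ and $X_j\times X$ are anisotropic, so \ref{degree} gives
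$$\theta(z_j)=\theta(\gamma)=\theta([X_j])=s(X_j)/p\quad\text{in }\zz/p.$$
This is non-zero by Lemma~\ref{isnorm} for $j\ge3$, and because $s(\pl^{p-1})=p$ for $j=2$.
\end{proof}

\begin{thebibliography}{HW09}

\bibitem[BB73]{BB73} A.~Bia{\l}ynicki-Birula, Some theorems on actions of algebraic groups, Ann. of Math. 98 (1973), 480--497.

\bibitem[BK05]{BK05} M.~Brion, S.~Kumar, Frobenius splitting methods in geometry and representation theory, Birkh\"auser, 2005.

\bibitem[Br05]{Br05} P.~Brosnan, On motivic decompositions arising from the method of Bia{\l}ynicki-Birula, Invent. Math. 161 (2005), 91--111.

\bibitem[HW09]{HW09} C.~Haesemeyer, C.~Weibel, Norm varieties and the chain lemma (after Markus Rost), in: Algebraic topology, Abel Symp. 4, Springer, 2009, 95--130.

\bibitem[KM13]{KM13} N.~Karpenko, A.~Merkurjev, On standard norm varieties, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 175--214.

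\bibitem[KM18]{KM18} N.~Karpenko, A.~Merkurjev, Motivic decomposition of compactifications of certain group varieties, J. Reine Angew. Math. 745 (2018), 41--58.

\bibitem[Ko07]{Ko07} J.~Koll\'ar, Lectures on resolution of singularities, Princeton Univ. Press, 2007.

\bibitem[LM07]{LM07} M.~Levine, F.~Morel, Algebraic cobordism, Springer, 2007.

\bibitem[MS10]{MS10} A.~Merkurjev, A.~Suslin, Motivic cohomology of the simplicial motive of a Rost variety, J. Pure Appl. Algebra 214 (2010), 2017--2026.

\bibitem[Ro98a]{Ro98a} M.~Rost, The motive of a Pfister form, preprint, 1998.

\bibitem[Ro98b]{Ro98b} M.~Rost, Construction of splitting varieties, preprint, 1998.

\bibitem[Se08]{Se08} N.~Semenov, Motivic decomposition of a compactification of a Merkurjev--Suslin variety, J. Reine Angew. Math. 617 (2008), 153--167; arXiv version of 2006.

\bibitem[SJ06]{SJ06} A.~Suslin, S.~Joukhovitski, Norm varieties, J. Pure Appl. Algebra 206 (2006), 245--276.

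\bibitem[Vo11]{Vo11} V.~Voevodsky, On motivic cohomology with $\zz/l$-coefficients, Ann. of Math. 174 (2011), 401--438.

\end{thebibliography}

\end{document}
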